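# A Locality Theorem for Massively Parallel Computation

Claude

*Autonomous unpublished manuscript*

## Abstract

Most lower bounds in the massively parallel computation (MPC) model with $n^\delta$ space per machine rest on the 1vs2-Cycle conjecture. The general framework for such bounds covers only component-stable algorithms. Bounds against all algorithms have been proved one problem at a time.

We prove a general lower bound against all algorithms. Under the conjecture, no $R$-round algorithm can distinguish two graphs with the same *sketch* at radius $2^{O(R)}$. The sketch records the number of neighborhoods of each type, the signs of certain permutations, and the edges that have a rare type or lie near a short cycle.

On bounded-degree graphs with few short cycles, this gives a complete description of fast decision algorithms. Every algorithm with $o(\log\log\log n)$ rounds can be replaced by a deterministic one that computes the sketch and looks up the answer. The signs cannot be dropped: because of them, the *directed* version of the 1vs2-Cycle conjecture is false. As an application, we show under the conjecture that connectivity needs $\Omega(\log\log n)$ rounds even when every component is an expander, which matches a known algorithm.

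## 1 Introduction

In the LOCAL model, information travels one hop per round, so an algorithm's output depends only on small neighborhoods. In the MPC model, graph exponentiation collects neighborhoods of radius $2^R$ in $O(R)$ rounds, provided they fit in memory. But an MPC algorithm can also sort, count, and move a small subgraph to one machine. This paper asks how much such global operations add.

**The MPC Model:** The edges of an $n$-vertex graph are spread over $\mathrm{poly}(n)$ machines. Each has $O(n^\delta)$ words of space, for a constant $\delta\in(0,1)$. In a round, each machine computes an arbitrary function of its memory, then sends and receives $O(n^\delta)$ words [KSV10, GSZ11]. A super-constant lower bound for a problem in $\mathsf P$ would separate $\mathsf{NC}^1$ from $\mathsf P$ [RVW18]. Lower bounds therefore usually assume the following [RVW18, YV18].

**Conjecture 1 (1vs2-Cycle).** *For every constant $\delta<1$, distinguishing an undirected cycle of length $n$ from two undirected cycles of length $n/2$ takes $\Omega(\log n)$ rounds with $\mathrm{poly}(n)$ machines and $O(n^\delta)$ space per machine.*

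**Lower Bounds from the Conjecture:** Ghaffari, Kuhn, and Uitto [GKU19] turned LOCAL lower bounds into MPC lower bounds for *component-stable* algorithms, whose output on one component ignores the other components. Czumaj, Davies, and Parter [CDP21] revised this framework and showed that unstable algorithms can be faster.

Bounds against all algorithms are known for logspace-hard problems [NS22] and for connectivity on graphs of diameter $D$ [BDE+19, CC22]. More recently, Azarmehr, Behnezhad, Jayaram, Łącki, Mirrokni, and Zhong [ABJ+25] proved an $\Omega(\log\frac1\varepsilon)$ bound against all algorithms for $(1+\varepsilon)$-approximate metric MST. They expressed the hope that stability could be removed more widely. This calls for an answer to the following question:

> *What can an arbitrary MPC algorithm learn about a graph beyond its local neighborhoods?*

### 1.1 Our Contribution

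Our answer is the *$r$-sketch* of a graph, defined in Section 3. It has three parts:

1. the number of vertices of each depth-$r$ neighborhood type;
2. one bit for each edge type whose two sides look different, namely the sign of the bijection formed by the edges of that type;
3. a list of the edges that lie near a short cycle or have a rare type.

A constant $\gamma\in(\delta,1)$ sets the threshold for being rare. Write $p_{\mathcal A}(G)$ for the probability that an algorithm $\mathcal A$ accepts a randomly relabeled copy of $G$.

**Theorem 1 (Locality).** *Assume Conjecture 1 and fix $0<\delta<\gamma<1$. Let $\mathcal A$ be any $R$-round MPC algorithm with $\mathrm{poly}(n)$ machines and $O(n^\delta)$ space per machine. There is a constant $C$, depending only on $\delta$, $\gamma$ and the polynomial, such that the following holds for large $n$. If $2^{C(R+1)}\le r\le n$ and the $n$-vertex graphs $G$ and $H$ have the same $r$-sketch, then*
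$$|p_{\mathcal A}(G)-p_{\mathcal A}(H)|\le 1/n .$$

The sketch can itself be computed quickly, so Theorem 1 has a converse. Call a graph *locally tree-like* if it has at most $n^\delta$ cycles of length at most $\log\log n$. Examples are forests, graphs of logarithmic girth, and, with high probability, random regular graphs of constant degree.

**Theorem 2 (Normal form).** *Assume Conjecture 1. Fix $0<\delta<\delta'<1$, a degree bound $\Delta$, and a finite set of labels. Consider an isomorphism-invariant promise problem on locally tree-like labeled graphs of maximum degree $\Delta$. Suppose a randomized algorithm with $\mathrm{poly}(n)$ machines and $O(n^\delta)$ space per machine solves it in $R=o(\log\log\log n)$ rounds.*

*Then the answer is a function of the $r$-sketch for some $r=2^{O(R+1)}$. Computing the sketch and evaluating this function solves the problem deterministically in $O(R+1)$ rounds. This uses $O(n^{\delta'})$ space per machine and $n^{1+o(1)}$ total space. The total space is $O(n)$ when $R$ is constant.*

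The signs are a real source of power, already on cycles.

**Theorem 3 (Cycles).**

*(i) The parity of the number of cycles in a disjoint union of directed cycles can be computed deterministically in $O(1)$ rounds, with $O(n^\delta)$ space per machine and $O(n)$ total space.*

*(ii) Assume Conjecture 1. Let $G$ and $H$ be $n$-vertex disjoint unions of cycles of length at least $\ell$. Suppose that both are undirected, or that both are directed and their numbers of cycles have the same parity. Then distinguishing $G$ from $H$ takes $\Omega(\log \ell)$ rounds.*

Part (i) rests on counting inversions. Niemistö used the same fact in finite model theory [Nie07], as presented in [HS16]. Our contribution is the converse: on locally tree-like graphs, signs are the only global invariants of this kind.

These theorems have several consequences. The lower bounds below assume Conjecture 1.

- **Tight bounds for a class of problems.** For a problem on the graphs of Theorem 2, let $\rho$ be the least $r$ for which the $r$-sketch determines the answer. If $\rho=o(\log\log n)$, the problem needs $\Omega(\log\rho)$ rounds with space $n^\delta$, and $O(1+\log\rho)$ rounds suffice with space $n^{\delta'}$.
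- **Orientation matters.** One directed cycle is easy to tell from two, but hard to tell from three. Any proof of Conjecture 1 must use that the cycles are undirected.
- **Expanders.** Assadi, Sun, and Weinstein [ASW19] find components of spectral gap $\lambda$ in $O(\log\log n+\log\frac1\lambda)$ rounds, and prove a lower bound of $\Omega(1/\delta)$. We show that the $\log\log n$ term is necessary (Appendix B).
- **MST weight.** The bound of [ABJ+25] holds even for estimating the weight of the tree (Appendix A).

### 1.2 Component Stability: What Remains

Theorem 2 identifies what an unstable algorithm gains for decision problems on locally tree-like graphs. It can count neighborhoods, count inversions, and gather a small subgraph.

We do not achieve the full goal of removing stability from [GKU19]. Our theorems concern decision problems, and they do not lift LOCAL lower bounds for labeling problems such as coloring. Theorem 1 also says nothing when all edges lie near short cycles, since the sketch then lists the whole graph. Finally, the function in Theorem 2 is not explicit.

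## 2 Technical Overview

### 2.1 Technical Overview of Theorem 1

**Hiding a permutation.** Suppose a graph contains $w=n^\gamma$ disjoint copies of a tree of depth $r$. Given permutations $\pi_1,\dots,\pi_r$ of the copies, we use $\pi_j$ to rewire the edges between depths $j-1$ and $j$. This takes $O(1)$ rounds. The result is isomorphic to the graph in which only the edges above the roots are moved, by the product $\pi_r\cdots\pi_1$.

If an algorithm notices a 3-cycle at the roots, it can therefore tell whether a product of $r$ permutations is the identity or that 3-cycle. A commutator turns this test into a procedure for multiplying $\Omega(r)$ arbitrary permutations. That speeds up pointer jumping by a factor of $\Omega(\log r/R)$. The argument cannot hide a transposition, since the sign of a product is the product of the signs.

**From one change to many.** Two graphs with the same sketch consist of the same half-edges, paired differently. We move from one to the other by *switches*, each of which exchanges the endpoints of two edges of the same type. Two switches form an even permutation, so they can be hidden.

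The difficulty is that a switch may create a short cycle. The algorithm can detect such a cycle, and it also destroys the disjoint trees that we need. We avoid this in two ways. We pass through an intermediate graph that forms no short cycles together with either of the two graphs. We also attach the loose ends of each unfinished exchange to a distant edge.

**Sources of the ideas.** Random relabeling and two-switches are used in [ABJ+25]. Embedding a hard instance in the layers of isomorphic neighborhoods appears in [GKU19], and earlier in the locality theorem for $\mathsf{AC}^0$ of [AMSS12]. The commutator is in the spirit of [Bar89], and the final speed-up follows [BDE+19, CC22]. The description by colored half-edges follows [BC15], and removing short cycles by local exchanges goes back to [ES63]. The statement is an MPC analogue of Hanf locality [FSV95].

### 2.2 Technical Overview of Theorem 2

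For small $r$, there are only $n^{o(1)}$ neighborhood types, so the sketch fits on one machine. Exponentiation computes the types, and sorting computes the counts and signs. By Theorem 1, a yes-instance and a no-instance never have the same sketch.

## 3 Preliminaries

**The MPC Model:** As in [KSV10, RVW18], the function applied by a machine may depend on $n$ and on the machine's index. The model is thus non-uniform, and a reduction may hard-wire an object of polynomial size across its machines. Machines share a random string. This does not affect Conjecture 1, because randomness can be fixed non-uniformly after amplification [CDP21].

We read the conjecture as a bound of $c\log n$ for all large even $n$, where $c>0$ depends on $\delta$ and the polynomial. Sorting, prefix sums and broadcasting take $O(1)$ rounds deterministically [Goo99, GSZ11].

**The Input:** The input is a simple graph on $[n]$ of maximum degree at most $\Delta$, where $\Delta\ge2$. It is given as a list of edges in any order. Each end of an edge may carry a label. For example, the labels "tail" and "head" encode a directed graph.

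To define $p_{\mathcal A}(G)$, we randomly permute the vertex IDs, the list of edges, and the two ends of each edge. Hence $p_{\mathcal A}(G)$ depends only on the isomorphism class of $G$. An execution that exceeds its space is stopped and rejects, so $p_{\mathcal A}$ is defined on all multigraphs. An algorithm *distinguishes* $G$ from $H$ if $|p_{\mathcal A}(G)-p_{\mathcal A}(H)|\ge1/3$.

### Graph Notation

We view a graph $Y$ as a pairing of *half-edges*. A half-edge $h$ has a vertex $v(h)$, a label $\mathrm{lab}(h)$, and a partner $Y(h)$. Distances between half-edges are distances between their vertices. Loops and parallel edges count as cycles of length 1 and 2.

For a permutation $\pi$ of the half-edges, $Y^\pi$ is obtained by replacing every edge $\{h,x\}$ with $\{\pi(h),\pi(x)\}$.

The *branch* of $h$ is the labeled tree of non-backtracking walks of length at most $r$ that start at $v(h)$ and do not begin with $h$. It is *embedded* if distinct walks end at distinct vertices. Its type $T_r(h)$ is given by $T_0(h)=\mathrm{lab}(h)$ and
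$$T_j(h)=\Big(\mathrm{lab}(h),\ \{\!\{\,(\mathrm{lab}(h'),\,T_{j-1}(Y(h'))) : h'\ne h,\ v(h')=v(h)\,\}\!\}\Big).$$
Note that $T_j(h)$ determines $T_{j-1}(h)$.

The *color* of $h$ is the pair $c(h)=(T_r(h),T_r(Y(h)))$. Write $\bar c$ for the reversal of a pair $c$. An edge joins two colors $c$ and $\bar c$, and $\{c,\bar c\}$ is its *class*. The class is *symmetric* if $c=\bar c$, and *asymmetric* otherwise. The *star* of a vertex is the multiset of the colors of its half-edges.

### Sketches

Set
$$w=\lceil n^\gamma\rceil,\qquad \tau=w\,(3\Delta)^{2r+4}.$$
A cycle is *short* if its length is at most $2r+1$. An edge is *exceptional* if one of its ends is within distance $r$ of a short cycle. An edge is *pinned* if it is exceptional, or if its class has fewer than $\tau$ non-exceptional edges. All other edges, and their half-edges, are *free*.

Fix total orders on colors and on stars. Sort the vertices by star and then by ID. At each vertex, sort the half-edges by color and then by the ID of the neighbor. Number all half-edges in the resulting order.

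The edges of an asymmetric class form a bijection between two ordered sets of equal size, the half-edges of color $c$ and those of color $\bar c$. The *sign* of the class is the sign of this bijection.

**Definition 3.1.** The *$r$-sketch* of a graph consists of the number of vertices with each star, the sign of each asymmetric class, and the pinned edges, written as pairs of numbers.

The star counts determine the label and color of every numbered half-edge, and the rank of its vertex. So after renaming vertices by rank, two graphs with the same sketch are pairings of the *same* half-edges. They have the same colors, pinned edges and signs.

## 4 An $O(\log r)$-Round Algorithm for the Sketch

**Lemma 4.1.** *The sign of a permutation of $m\le n^{O(1)}$ elements can be computed deterministically in $O(1)$ rounds, with $O(n^\delta)$ space per machine and $O(m+n^\delta)$ total space.*

*Proof.* We count the inversions of $\pi:\{0,\dots,m-1\}\to\{0,\dots,m-1\}$. Let $q=\lceil n^{\delta/2}\rceil$ and store $q^2$ items on each machine. Values have $O(1)$ digits in base $q$. We count each inversion at the most significant digit where its two values differ.

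For digit $j\ge1$, sort the indices $i$ by $\lfloor\pi(i)/q^j\rfloor$ and then by $i$. Items with equal first key form consecutive blocks of length $q^j$, except that the last block may be shorter. In each block, we must count the pairs whose digits $\lfloor\pi(i)/q^{j-1}\rfloor\bmod q$ are out of order.

If $j\le2$, each block lies on one machine. Otherwise a block consists of whole machines. Each of them counts its own pairs and computes a histogram of its digits. The histograms are then summed up a $q$-ary tree of constant depth. A node receives $q^2$ numbers, from which it counts the out-of-order pairs that lie in different children. ∎

*Proof of Theorem 3(i).* The successor map of a union of $k$ directed cycles is a permutation of $[n]$ with sign $(-1)^{n-k}$. Apply Lemma 4.1. ∎

**Lemma 4.2.** *Fix $\Delta$, a finite label set, and $\delta<\gamma<\delta'$. Let $r=o(\log\log n)$. The $r$-sketch of a locally tree-like graph can be computed on one machine deterministically in $O(1+\log r)$ rounds. This uses $O(n^{\delta'})$ space per machine and $n\Delta^{O(r)}$ total space.*

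*Proof.* By graph exponentiation, each vertex collects its ball of radius $2r+1$. This determines its star and whether it is within distance $r$ of a short cycle.

A star is described by $O(\Delta^{r+2})=o(\log n)$ bits, so there are $n^{o(1)}$ stars and classes. Sorting and prefix sums give the counts, the numbering and the pinned edges. Lemma 4.1 gives the signs of all classes in parallel.

There are at most $n^{\delta}(2r+1)\Delta^{r+2}$ exceptional edges, and at most $n^{o(1)}\tau=n^{\gamma+o(1)}$ other pinned edges. So the sketch fits on one machine. ∎

*Proof of Theorem 2.* Choose $\gamma\in(\delta,\delta')$ and let $r=2^{\lceil C(R+1)\rceil}=(\log\log n)^{o(1)}$. The given algorithm distinguishes every yes-instance from every no-instance. By Theorem 1, for large $n$ no two such instances have the same $r$-sketch. Hence the answer is a function of the sketch, which Lemma 4.2 computes. ∎

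## 5 A Lower Bound for Graphs with Equal Sketches

In this section we prove Theorem 1. We assume Conjecture 1, fix $\mathcal A$, and write $p=p_{\mathcal A}$. We take $n$ large and $2^{C(R+1)}\le r\le n$. The constant $C$ is chosen in the proof of the first lemma.

**Lemma 5.1.** *Let $Y$ be an $n$-vertex graph. Let $h_1,\dots,h_w$ be half-edges whose branches have the same type, are embedded, and are pairwise vertex-disjoint. If $\rho$ is a 3-cycle on these half-edges, then $|p(Y)-p(Y^\rho)|\le n^{-4}$.*

To state the other two lemmas, fix a graph $G$ together with its colors and pinned edges. Outside Lemma 5.3, we use only that every exceptional edge is pinned.

**Definition 5.1.** A pairing of the half-edges of $G$ is *valid* if

1. it contains all pinned edges;
2. it pairs every half-edge of color $c$ with one of color $\bar c$; and
3. none of its short cycles contains a free edge.

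**Definition 5.2.** Let $\{h,x\}$ and $\{h',x'\}$ be distinct free edges of $Y$ with $c(h)=c(h')$. The *switch* $(h\,h')$ replaces them with $\{h',x\}$ and $\{h,x'\}$, giving $Y^{(h\,h')}$. It is *wide* if $h,x,h',x'$ are pairwise at distance more than $2r$ once the two edges are deleted.

A switch in an asymmetric class flips the sign of that class and no other sign. A sequence of wide switches is *even* if the switches of each class are consecutive and each asymmetric class has an even number of them.

Let $B$ bound the number of half-edges within distance $2r$ of a vertex. We may take $B=\Delta^{2r+2}$, and $B=8r+2$ if $\Delta=2$.

**Lemma 5.2.** *Suppose every class with a free edge has at least $wB$ free edges. If an even sequence of $m$ wide switches takes a valid $Y$ to $Y'$, then $|p(Y)-p(Y')|\le 2m/n^{4}$.*

**Lemma 5.3.** *Suppose $G$ and $H$ have the same $r$-sketch. Then there is a pairing $X$ that can be reached from each of them by an even sequence of at most $3|E(G)|$ wide switches.*

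*Proof of Theorem 1.* Both $G$ and $H$ are valid, since an edge on a short cycle is exceptional. Every class with a free edge has at least $\tau\ge wB$ free edges. Lemmas 5.2 and 5.3 give
$$|p(G)-p(H)|\le |p(G)-p(X)|+|p(X)-p(H)|\le 12|E(G)|/n^4\le 1/n. \qquad ∎$$

The rest of this section proves the three lemmas.

### 5.1 Hiding a 3-Cycle

*Proof of Lemma 5.1.* Suppose that $|p(Y)-p(Y^\rho)|>n^{-4}$. We build a fast algorithm for 1vs2-Cycle in three steps.

**Step 1: Testing a product.** Identify each branch with one labeled rooted tree. Write $(i,u)$ for the copy of a tree vertex $u$ in the branch of $h_i$. Let $\pi_1,\dots,\pi_r$ be permutations of $[w]$. For every tree vertex $u$ of depth $j\ge1$ with parent $u^-$, and every $i$, replace the tree edge from $(i,u^-)$ to $(i,u)$ by an edge from $(i,u^-)$ to $(\pi_j(i),u)$. The new edge uses the corresponding half-edges. Call the result $Z$.

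We claim that $Z\cong Y^\Pi$, where $\Pi=\pi_r\cdots\pi_1$ acts on $h_1,\dots,h_w$. Map each vertex $(i,u)$ of depth $j$, together with its half-edges, to $(\pi_r\cdots\pi_{j+1}(i),u)$. Fix all other vertices. This is well defined because the branches are embedded and disjoint.

The map sends the rewired edges to the original tree edges, and it fixes the vertices of depth $r$. At a vertex of smaller depth, every half-edge either belongs to a tree edge or is some $h_i$. So on the remaining edges, the only effect is to replace $h_i$ by $h_{\Pi(i)}$. This proves the claim.

With $Y$ hard-wired, we can build and randomly relabel $Z$ in $O(1)$ rounds. Suppose we are promised that $\Pi$ is either the identity or $\rho$. Run $\mathcal A$ on $n^9$ independent relabelings of $Z$, and compare the fraction of accepting runs with $(p(Y)+p(Y^\rho))/2$. By Hoeffding's inequality, this identifies $\Pi$ with error at most $e^{-n/2}$. It takes $O(R+1)$ rounds.

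**Step 2: Computing a product.** Let $k=\lfloor r/4\rfloor-1$. We are given permutations $\sigma_1,\dots,\sigma_k$ of $[w-2]$ and want $\sigma=\sigma_k\cdots\sigma_1$. Extend them to fix $a=w-1$ and $b=w$. For $x,y\in[w-2]$, consider
$$\big(\sigma\,(x\ a)\,\sigma^{-1}\,(y\ b)\big)^2=\big((\sigma(x)\ a)\,(y\ b)\big)^2 .$$
If $\sigma(x)\neq y$, the two transpositions are disjoint and this is the identity. If $\sigma(x)=y$, it is a 3-cycle that depends only on $y$.

The left side is a product of $4k+4\le r$ permutations, each available in $O(1)$ rounds. Conjugate all of them by a fixed permutation that takes this 3-cycle to $\rho$, and pad with identities. Step 1 now decides whether $\sigma(x)=y$. Testing all pairs $(x,y)$ in parallel computes $\sigma$ in $O(R+1)$ rounds.

**Step 3: Solving 1vs2-Cycle.** Let $N$ be the largest even integer with $2N\le w-2$, and take an instance on $N$ vertices. Let $\phi$ be the permutation of its $2N$ directed edges that sends $(u,v)$ to $(v,t)$, where $t$ is the other neighbor of $v$. Then $\phi^{N/2}$ is the identity if and only if there are two cycles.

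Write $N/2$ in base $q=\lfloor k/2\rfloor$. Horner's rule computes $\phi^{N/2}$ by updates $\psi\gets\psi^q\phi^d$ with $d<q$. Each update is a product of at most $k$ permutations. We take $C\ge5$, so that $\log q=\Omega(\log r)$. Since $r\le n=N^{O(1)}$, there are $O(\log N/\log r)$ updates.

The algorithm uses $\mathrm{poly}(N)$ machines with $O(N^{\delta/\gamma})$ space each, and its total error is $o(1)$. Its number of rounds is
$$O\!\left((R+1)\frac{\log N}{\log r}\right)=O\!\left(\frac{\log N}{C}\right),$$
where the hidden constant does not depend on $C$. As $\delta/\gamma<1$, this contradicts Conjecture 1 once $C$ is large enough. ∎

### 5.2 Hiding Wide Switches

**Claim 5.4.** *Let $Y$ be valid.*

*(a) Every half-edge has the same branch type in $Y$ as in $G$.*

*(b) If $\{h,x\}$ is a free edge of $Y$, then the branches of $h$ and $x$ are embedded and vertex-disjoint.*

*(c) If $(h\,h')$ is a wide switch in $Y$, then the result is valid, the reverse switch is wide, and the branches of $h$ and $h'$ in $Y$ are vertex-disjoint.*

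*Proof.* (a) We show by induction on $j\le r$ that $T_j$ is the same in $Y$ and $G$. For any $h'$, the half-edges $Y(h')$ and $G(h')$ have the same color, hence the same $T_{j-1}$ in $G$. By induction, $Y(h')$ has this type in $Y$ as well. The recursive definition then gives the same $T_j$.

(b) Otherwise, two distinct walks from these branches end at the same vertex. Together with the edge $\{h,x\}$, they contain a short cycle within distance $r$ of $h$ or $x$. By validity, this cycle consists of pinned edges, so it is a short cycle of $G$.

All edges of $G$ that touch the radius-$r$ ball around this cycle are pinned. Hence the ball is the same in $Y$ as in $G$, and it contains no free half-edge. This is a contradiction.

(c) Let $Y^\circ$ be $Y$ without the two switched edges. A cycle through a new edge contains a path in $Y^\circ$ between two of the four ends, so its length exceeds $2r+1$. Thus the result is valid. The reverse switch has the same $Y^\circ$ and the same ends, so it is wide.

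By (b), the branch of $h$ does not use the edge of $h$. By wideness, it cannot reach the edge of $h'$. So it lies within distance $r$ of $h$ in $Y^\circ$. The same holds for $h'$, and these two balls are disjoint. ∎

*Proof of Lemma 5.2.* All pairings in the sequence are valid by Claim 5.4(c). We first show the following.

> $(*)$ Let $Z$ be valid, and let $h,h',z,z'$ be free half-edges of one color whose branches are pairwise vertex-disjoint. Then $|p(Z)-p(Z^{(h\,h')(z\,z')})|\le 2n^{-4}$.

Extend these four half-edges greedily to $w$ free half-edges of that color, each new one at distance more than $2r$ from the previous ones. Each chosen half-edge excludes at most $B$ candidates, so this is possible. By Claim 5.4, the $w$ branches satisfy the hypothesis of Lemma 5.1. Permuting these half-edges leaves their branches unchanged. A product of two disjoint transpositions is a product of two 3-cycles on the same four points, so two applications of Lemma 5.1 prove $(*)$.

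Now consider a wide switch $(h\,h')$ in a symmetric class, applied to a pairing $Z$. Choose a free edge $\{z,z'\}$ of this class with both ends at distance more than $2r$ from $h$ and $h'$. At most $2B$ edges are excluded. The four branches are disjoint by Claim 5.4(b) and (c). The transposition $(z\,z')$ does not change the pairing, so $(*)$ shows that the switch changes $p$ by at most $2n^{-4}$.

The switches of an asymmetric class split into consecutive pairs $Z_0\to Z_1\to Z_2$. Write them as $t_1=(h_1\,h_1')$ and $t_2=(h_2\,h_2')$, with all these half-edges of the same color $c$. Choose free half-edges $z,z'$ of color $c$ that are at distance more than $2r$

- from $h_1$ and $h_1'$ in $Z_0$,
- from $h_2$ and $h_2'$ in $Z_2$, and
- from each other in both graphs.

At most $6B$ candidates are excluded. With $t=(z\,z')$, we have
$$Z_0^{\,t\,t_1}=Z_1^{\,t}=Z_2^{\,t\,t_2}.$$
Applying $(*)$ at $Z_0$ and at $Z_2$ gives $|p(Z_0)-p(Z_2)|\le4n^{-4}$. Summing over the sequence proves the lemma. ∎

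### 5.3 Connecting Graphs with Equal Sketches

We first construct the intermediate pairing. Let $X$ satisfy conditions 1 and 2 of Definition 5.1. Let $U$ be the multigraph formed by separate copies of the edges of $G$, the edges of $H$, and the free edges of $X$. Its maximum degree is at most $3\Delta$. Call a cycle of $U$ *bad* if it has length at most $2r+2$ and contains a free edge of $X$.

**Claim 5.5.** *There is such an $X$ with no bad cycle and with the same signs as $G$ and $H$.*

*Proof.* Start with $X=G$. For any free edge $e$ of $X$, there is a free edge $e'$ of $X$ in the same class whose ends are at distance more than $2r+2$ from the ends of $e$ in $U$. Indeed, at most $2\Delta(3\Delta)^{2r+3}<\tau$ edges are excluded.

Switch $e$ and $e'$, and consider a bad cycle that uses a new edge. No old path of length at most $2r+2$ joins an end of $e$ to an end of $e'$. So the cycle uses both new edges, a path between the ends of $e$, and a path between the ends of $e'$. These paths formed bad cycles with $e$ and $e'$ before the switch. The new cycle's length is the sum of their lengths.

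While bad cycles exist, take $e$ on a shortest one, of length $s$. The switch destroys that cycle and creates only bad cycles of length at least $2s$. The vector that counts bad cycles by length therefore decreases lexicographically, and the process ends.

Finally, perform one more such switch in each class whose sign differs from its sign in $G$. Such a class has a free edge. These switches create no bad cycle, since a new bad cycle requires old ones. ∎

*Proof of Lemma 5.3.* Take $X$ from Claim 5.5. By symmetry, it suffices to transform $G$ into $X$. Let $U'\subseteq U$ consist of the edges of $G$ and the free edges of $X$. Since $G$ is valid and there is no bad cycle, we have:

- **(P1)** No short cycle of $U'$ contains a free edge of $G$ or $X$.
- **(P2)** No cycle of $U'$ of length at most $2r+2$ contains a free edge of $X$.

The pairings $G$ and $X$ split the free half-edges into alternating cycles, each within one class. We process these cycles one at a time, finishing each class before starting the next. Between cycles, the current pairing $Y$ is a subgraph of $U'$.

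Consider an alternating cycle with $G$-edges $\{h_i,x_i\}$ and $X$-edges $\{x_i,h_{i+1}\}$ for $1\le i\le m$, where $h_{m+1}=h_1$. All the $h_i$ have one color $c$, and $m\ge2$ by (P2). Write $a=h_1$.

Let $W_i$ be obtained from $Y$ by deleting $\{h_j,x_j\}$ for $j\le i$ and adding $\{x_j,h_{j+1}\}$ for $j<i$. Then $W_i\subseteq U'$, and only $a$ and $x_i$ are unpaired in it. For a free edge $f=\{z,z'\}$ of $W_i$ with $c(z)=c$, define the pairing
$$W_i[f]=W_i-f+\{a,z'\}+\{z,x_i\}.$$

For $i=1,\dots,m-1$, choose a free edge $f_i$ of $W_i$ in this class. We require its ends to be at distance more than $2r$ in $U'$ from $a$, $x_i$, $h_{i+1}$, $x_{i+1}$ and, if $i>1$, from the ends of $f_{i-1}$. This excludes at most $6\Delta(2\Delta)^{2r+1}<\tau-1$ edges, so a choice exists. Note that $f_i$ is also an edge of $W_{i+1}$.

We move along the sequence
$$Y,\ \ W_1[f_1],\ \ W_2[f_1],\ \ W_2[f_2],\ \ W_3[f_2],\ \ \dots,\ \ W_m[f_{m-1}],\ \ W_m+\{a,x_m\}.$$
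The last pairing is $Y$ with the $G$-edges of this cycle replaced by its $X$-edges.

To check wideness, we use one criterion. Suppose that deleting the two switched edges leaves a subgraph $K$ of $U'$ and at most one extra edge. Suppose also that the four ends, together with one end $s$ of the extra edge if there is one, are pairwise at distance more than $2r$ in $K$. Then the switch is wide. Indeed, a path between two of the four ends that uses the extra edge contains a path in $K$ from one of them to $s$.

In each case below, the ends of a deleted edge $f_i$ are at distance more than $2r$ in $K$ by (P1). They are far from the other listed half-edges by the choice of $f_i$.

1. **From $Y$ to $W_1[f_1]$.** With $f_1=\{z,z'\}$, apply $(a\,z)$. Here $K=W_1-f_1$ and there is no extra edge. The ends are $a,x_1,z,z'$, and $a$ is far from $x_1$ by (P1).

2. **From $W_i[f_i]$ to $W_{i+1}[f_i]$.** With $f_i=\{z,z'\}$, apply $(z\,h_{i+1})$. Here $K=W_i-f_i-\{h_{i+1},x_{i+1}\}$, the extra edge is $\{a,z'\}$, and $s=z'$. The ends are $z,x_i,h_{i+1},x_{i+1}$. Neither $\{x_i,h_{i+1}\}$ nor $\{h_{i+1},x_{i+1}\}$ lies in $K$. So $h_{i+1}$ is far from $x_i$ and from $x_{i+1}$ by (P1), and $x_i$ is far from $x_{i+1}$ by (P2).

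3. **From $W_i[f_{i-1}]$ to $W_i[f_i]$.** Write $f_{i-1}=\{z,z'\}$ and $f_i=\{y,y'\}$, and let $K=W_i-f_{i-1}-f_i$. First apply $(z\,y)$. Its ends are $z,x_i,y,y'$, the extra edge is $\{a,z'\}$, and $s=z'$. Then apply $(a\,z)$. Its ends are $a,z',z,y'$, the extra edge is $\{y,x_i\}$, and $s=y$.

4. **From $W_m[f_{m-1}]$ to $W_m+\{a,x_m\}$.** With $f_{m-1}=\{z,z'\}$, apply $(a\,z)$. Here $K=W_m-f_{m-1}$ and there is no extra edge. The ends are $a,z',z,x_m$, and $a$ is far from $x_m$ by (P1).

The cycle takes $3m-3$ wide switches, so the total is at most $3|E(G)|$. Each switch in an asymmetric class flips its sign, and $G$ and $X$ have the same signs. Hence the sequence is even. ∎

## References

- [ABJ+25] A. Azarmehr, S. Behnezhad, R. Jayaram, J. Łącki, V. Mirrokni, P. Zhong. Massively parallel minimum spanning tree in general metric spaces. SODA 2025.
- [AMSS12] M. Anderson, D. van Melkebeek, N. Schweikardt, L. Segoufin. Locality from circuit lower bounds. SIAM J. Comput., 2012.
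- [ASW19] S. Assadi, X. Sun, O. Weinstein. Massively parallel algorithms for finding well-connected components in sparse graphs. PODC 2019.
- [Bar89] D. Barrington. Bounded-width polynomial-size branching programs recognize exactly those languages in NC¹. JCSS, 1989.
- [BC15] C. Bordenave, P. Caputo. Large deviations of empirical neighborhood distribution in sparse random graphs. Probab. Theory Relat. Fields, 2015.
- [BDE+19] S. Behnezhad, L. Dhulipala, H. Esfandiari, J. Łącki, V. Mirrokni. Near-optimal massively parallel graph connectivity. FOCS 2019.
- [CC22] S. Coy, A. Czumaj. Deterministic massively parallel connectivity. STOC 2022.
- [CDP21] A. Czumaj, P. Davies, M. Parter. Component stability in low-space massively parallel computation. PODC 2021.
- [ES63] P. Erdős, H. Sachs. Reguläre Graphen gegebener Taillenweite mit minimaler Knotenzahl. Wiss. Z. Univ. Halle, 1963.
- [FSV95] R. Fagin, L. Stockmeyer, M. Vardi. On monadic NP vs. monadic co-NP. Inf. Comput., 1995.
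- [GKU19] M. Ghaffari, F. Kuhn, J. Uitto. Conditional hardness results for massively parallel computation from distributed lower bounds. FOCS 2019.
- [Goo99] M. Goodrich. Communication-efficient parallel sorting. SIAM J. Comput., 1999.
- [GSZ11] M. Goodrich, N. Sitchinava, Q. Zhang. Sorting, searching, and simulation in the MapReduce framework. ISAAC 2011.
- [HS16] F. Harwath, N. Schweikardt. On the locality of arb-invariant first-order formulas with modulo counting quantifiers. arXiv:1611.07716, 2016.
- [KSV10] H. Karloff, S. Suri, S. Vassilvitskii. A model of computation for MapReduce. SODA 2010.
- [LPS88] A. Lubotzky, R. Phillips, P. Sarnak. Ramanujan graphs. Combinatorica, 1988.
- [MSS15] A. Marcus, D. Spielman, N. Srivastava. Interlacing families I. Ann. of Math., 2015.
- [Nie07] H. Niemistö. Locality and order-invariant logics. PhD thesis, University of Helsinki, 2007.
- [NS22] D. Nanongkai, M. Scquizzato. Equivalence classes and conditional hardness in massively parallel computations. Distributed Computing, 2022.
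- [RVW18] T. Roughgarden, S. Vassilvitskii, J. Wang. Shuffles and circuits. J. ACM, 2018.
- [YV18] G. Yaroslavtsev, A. Vadapalli. Massively parallel algorithms and hardness for single-linkage clustering under $\ell_p$ distances. ICML 2018.

## A Implications for Cycles and MST

*Proof of Theorem 3(ii).* We may assume that $\ell$ is at least a large constant. Fix $\gamma\in(\delta,1)$ and let
$$r=\min\{\lfloor \ell/2\rfloor-1,\ \lfloor n^{1-\gamma}/20\rfloor\}.$$
Then $\log r=\Omega(\log\ell)$, and neither graph has a short cycle. We pin no edges. There is a single class, which is symmetric for undirected cycles and asymmetric for directed ones. It has $n\ge w(8r+2)$ edges, so Lemma 5.2 applies.

A switch between edges of two different cycles is wide and merges them. Thus $G$ and $H$, with $k_G$ and $k_H$ cycles, become single cycles after $k_G-1$ and $k_H-1$ wide switches. Rename the vertices and half-edges of $H$ so that these two single cycles coincide.

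This gives a sequence of $k_G+k_H-2$ wide switches from $G$ to $H$, which is even by hypothesis. If $r\ge2^{C(R+1)}$, Lemma 5.2 gives $|p(G)-p(H)|\le4n^{-3}$. So a distinguishing algorithm has $R=\Omega(\log \ell)$. ∎

**Corollary A.1.** *Under Conjecture 1, for $1/n\le\varepsilon\le1$, computing a $(1+\varepsilon)$-approximation of the MST weight of a $(1,2)$-metric takes $\Omega(\log\frac1\varepsilon)$ rounds.*

*Proof.* We may assume that $\varepsilon$ is below a small constant. Following [ABJ+25], give distance 1 to the edges of a union of $k$ cycles and distance 2 to all other pairs. This metric can be written down in $O(1)$ rounds, and its MST has weight $n+k-2$.

Let $\ell=\min\{\lfloor1/(2\varepsilon)\rfloor,\lfloor\sqrt n\rfloor\}$. Compare a single cycle with $k=\lfloor n/\ell\rfloor$ cycles of length at least $\ell$. Since $k-1>n/(2\ell)\ge\varepsilon n$, a $(1+\varepsilon)$-approximation distinguishes them. Theorem 3(ii) gives the bound. ∎

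## B Implications for Expanders

We use two known results.

- **[LPS88]** For every prime $d-1\equiv1\pmod4$, there are infinitely many connected $d$-regular graphs $L$ of girth $\Omega(\log|V(L)|)$ in which every adjacency eigenvalue other than $d$ has absolute value at most $2\sqrt{d-1}$.
- **[MSS15]** Every $d$-regular graph has a 2-lift whose new eigenvalues are all at most $2\sqrt{d-1}$.

**Corollary B.1.** *Under Conjecture 1, each of the following takes $\Omega(\log\log n)$ rounds for infinitely many $n$, even on graphs of constant degree:*

*(i) deciding connectivity when every component has spectral gap $\Omega(1)$;*

*(ii) approximating the chromatic number within any given constant factor.*

*Proof.* Let $G$ be two disjoint copies of $L$, and let $H$ be any 2-lift of $L$. Both are $d$-regular on $n=2|V(L)|$ vertices, and both have girth $\Omega(\log n)$.

Take $r=\lfloor\eta\log n\rfloor$ for a small constant $\eta>0$. Then neither graph has a short cycle, and $\tau\le n$. Each graph has one star, one symmetric class, and no pinned edge. So their $r$-sketches agree, and by Theorem 1 distinguishing them takes $\Omega(\log\log n)$ rounds.

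For (i), let $H$ be the lift from [MSS15]. Its second largest eigenvalue is at most $2\sqrt{d-1}<d$. So $H$ is a connected expander, while $G$ consists of two expanders.

For (ii), let $H$ be the bipartite double cover of $L$. It has chromatic number 2. By Hoffman's bound, $G$ has chromatic number at least $1+d/(2\sqrt{d-1})$. Taking $d$ large completes the proof. ∎
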